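\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\m}{\mathbf m}
\newcommand{\n}{\mathbf n}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Isometric embeddings of surfaces in $\R^4$]
{Smooth isometric embeddings of closed surfaces\\ of given isotopy type in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every closed Riemannian surface other than the projective plane has a $C^\infty$ isometric embedding into $\R^4$. If the surface is orientable, or its curvature is negative somewhere, the isotopy type can be prescribed. In particular, every knotted torus is isotopic to a flat one.
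\end{abstract}
\maketitle

\section*{Introduction}

Let $M$ be a compact connected surface with a Riemannian metric $g$. Metrics and maps are of class $C^\infty$ unless otherwise stated. For $f:M\to\R^4$ we write $g_f:=df\cdot df$. The map $f$ is {\it isometric} if $g_f=g$, and {\it strictly short} if $g-g_f$ is positive definite. Every embedding becomes strictly short after a homothety.

Kurono and Umehara \cite{KU} showed that each isotopy type of M\"obius strips in $\R^3$ can be made from a flat rectangle. Earlier, R\o gen \cite{R} had found flat representatives for all compact surfaces with boundary. In these theorems the metric cannot be fixed in advance. For instance, the rectangle must have aspect ratio greater than $\sqrt3$, as conjectured in \cite{HW} and proved by Schwartz \cite{S}. One would like to prescribe both the metric and the isotopy type, and to allow closed surfaces. Since $\R^3$ contains no closed flat surface, the first space in which this could be possible is $\R^4$. We prove two theorems.

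\medskip\noindent
{\bf Theorem A.} {\it Every closed Riemannian surface which is not diffeomorphic to the projective plane has a $C^\infty$ isometric embedding into $\R^4$.}

\medskip
The exception is necessary: a projective plane of positive curvature has no such embedding (\cite{GR}; see Proposition \ref{prop:obstruction}). The best dimension previously known for embeddings was five, due to Gromov \cite[\S3.2.4]{G1}. For {\it immersions} into $\R^4$, Poznyak \cite{P} treated discs, further cases are found in \cite{G1}, and a recent preprint of OpenAI \cite{O} treats all closed surfaces. An immersed surface in $\R^4$ has double points in general, and these persist under perturbation. See \cite{GR,G2} for the history of the problem.

\medskip\noindent
{\bf Theorem B.} {\it Let $f:(M,g)\to\R^4$ be a strictly short embedding. Suppose that
\begin{enumerate}
\item[(i)] $f$ has a nowhere vanishing normal vector field, or
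\item[(ii)] the Gaussian curvature of $g$ is negative at some point.
\end{enumerate}
Then $f$ is a uniform limit of $C^\infty$ isometric embeddings isotopic to $f$.}

\medskip
Thus the $C^1$ theorem of Nash and Kuiper \cite{N1,K} holds in the class $C^\infty$ for these surfaces in $\R^4$. Condition (i) is automatic when $M$ is orientable or has boundary, and it is necessary when the curvature is positive. Condition (ii) is automatic when $M$ is closed and $\chi(M)<0$. Metrics of constant curvature give the following counterpart of the results of \cite{KU,R} for closed surfaces.

\medskip\noindent
{\bf Corollary C.} {\it Every embedded torus in $\R^4$, and every embedded Klein bottle with normal Euler number zero, is isotopic to a flat one, and the flat metric can be prescribed. Every knotted sphere is isotopic to one of curvature $1$. Every embedded closed surface with $\chi<0$ is isotopic to one of curvature $-1$.}

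\medskip
Just two cases remain undecided: flat Klein bottles with non-zero normal Euler number, and projective planes whose curvature has minimum zero.

As in \cite{N1}, we add tensors $a^2dx^2$ to the induced metric one at a time, by corrugations. We choose $x$ so that its level curves have non-zero geodesic curvature, and corrugate perpendicularly to their osculating planes. The isometry equations can then be solved to all orders in the wavelength. Moreover, the surface remains locally a graph over these planes, so it stays embedded (Section 3). The remaining error is removed by an iteration (Section 2). To dispense with (i), we confine the zero of the normal field to a point of negative curvature, and change this point once during the construction (Section 4).

The iteration uses Nash's smoothing \cite{N2} and K\"all\'en's idea \cite{Ka} of absorbing errors into the amplitudes. Oscillating errors are removed in a related way in \cite{CHI}. The loops of Section 3 are obtained by reparametrization, as in Gromov's convex integration \cite{G1}. Our proof does not use \cite{O}. We know only the statement of that theorem, and claim no priority for those parts of the method which are already needed for immersions.

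\section{Preliminaries}

We assume that $M$ is closed; surfaces with boundary are reduced to this case in Section 4. We denote the $C^l$-norm by $\|\cdot\|_l$. Products of $1$-forms are symmetric products. For an immersion $f:M\to\R^4$, let $\II=\II_f$ be the second fundamental form, with values in the normal plane, and $K$ the Gaussian curvature. The Gauss equation is
\begin{equation}\label{eq:gauss}
K\,|v\wedge v'|^2=\II(v,v)\cdot\II(v',v')-|\II(v,v')|^2 .
\end{equation}
An embedding has a nowhere vanishing normal field if and only if its normal Euler number is zero. By theorems of Whitney (see \cite{M}), this number is zero when $M$ is orientable, and is always congruent to $2\chi(M)$ modulo $4$. We recall the resulting obstruction.

\begin{proposition}[cf.\ \cite{GR}]\label{prop:obstruction}
An immersion with $K>0$ has a nowhere vanishing normal field. Hence no projective plane of positive curvature embeds isometrically into $\R^4$.
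\end{proposition}

\begin{proof}
By \eqref{eq:gauss}, $|\operatorname{tr}\II|^2=|\II|^2+2K>0$.
\end{proof}

We call $f$ {\it non-planar} if $\II$ has no zeros. Since $\II$ has six components, transversality makes any immersion non-planar by a $C^\infty$-small perturbation. The perturbation can be taken to vanish near a compact set on which $\II\ne0$.

A point is {\it elliptic} if
$$\II=(\alpha^2-\beta^2)\,e_1+2\alpha\beta\,e_2$$
there, for some basis $\alpha,\beta$ of the cotangent plane and some basis $e_1,e_2$ of the normal plane. This is an open condition. At an elliptic point, $v\mapsto\II(v,v)$ induces a diffeomorphism from the circle of tangent lines to the circle of normal rays.

\medskip\noindent
{\bf (Disc systems)} Consider finitely many charts $(x_j,y_j)$, each defined on a neighborhood of its closed unit disc. We set
$$\rho_j:=1-x_j^2-y_j^2,\qquad U_j:=\{\rho_j>0\},\qquad C_j:=\partial U_j,\qquad v_j:=\partial/\partial y_j .$$
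A point lying on two of the circles $C_j$ is a {\it crossing}.

\begin{definition}
The charts form a {\it disc system} if
\begin{enumerate}
\item[(D1)] the circles are pairwise transverse,
\item[(D2)] each level curve of $x_j$ meets each $C_k\cap\bar U_j$ in a finite set,
\item[(D3)] at a crossing $p$, the covectors $dx_j$ with $p\in\bar U_j$ are pairwise independent.
\end{enumerate}
A metric is {\it admissible} if, for each $j$, the level curves of $x_j$ have nowhere vanishing geodesic curvature on $\bar U_j$.
\end{definition}

Admissibility is a $C^1$-open condition on the metric. Any finite family of charts becomes a disc system after an arbitrarily small change. Indeed, rescaling the charts one after another gives (D1), by Sard's theorem. We then rotate the charts one after another, which does not move the discs. For almost all angles, $x_j$ is a Morse function on each $C_k$ and (D3) holds.

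\begin{definition}
A non-planar embedding is {\it adapted} to a disc system if it has a continuous normal field $\nu$, without zeros on $\bigcup\bar U_j$, such that
\begin{enumerate}
\item[(A1)] $\II(v_j,v_j)\cdot\nu>0$ on $C_j$ for all $j$,
\item[(A2)] $K|v_j\wedge v_k|^2+(\II(v_j,v_k)\cdot\m_j)^2>0$ on $C_j\cap C_k$ for all $j\ne k$,
\end{enumerate}
where $\m_j:=\II(v_j,v_j)/|\II(v_j,v_j)|$.
\end{definition}

These conditions are $C^2$-open. By \eqref{eq:gauss}, condition (A2) is equivalent to
\begin{equation}\label{eq:A2}
\II(v_j,v_j)\cdot\II(v_k,v_k)>|\II(v_j,v_k)\wedge\m_j|^2 .
\end{equation}

\begin{lemma}\label{lem:start}
Let $f$ be a non-planar embedding and $\nu$ a normal field without zeros on $\bigcup\bar U_j$. Suppose that {\rm(A1)} and {\rm(A2)} hold at the points of a compact set $D$, which may be empty. Then there is an adapted embedding $\tilde f$, equal to $f$ near $D$, for which $\|\tilde f-f\|_1$ and $\|g_{\tilde f}-g_f\|_1$ are arbitrarily small.
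\end{lemma}

\begin{proof}
We may take $\nu$ smooth and of unit length near $\bigcup\bar U_j$. For a function $u$ supported there,
$$g_{f+u\nu}=g_f-2u\,\II\cdot\nu+du^2+u^2\,d\nu\cdot d\nu .$$
So if $\|u\|_1\to0$ and $\|u\|_2$ stays bounded, both the map and its metric converge in $C^1$. At a point where $u=du=0$, the form $\II$ changes by $(\operatorname{Hess}u)\nu$. We make two such changes, replacing $\nu$ by its normalized normal part after each. Let $\omega$ be a compactly supported function on $\R$, equal to $1$ near $0$.

Let $E$ be the finite set consisting of the crossings and of the points where some $v_j$ is tangent to $C_j$. In coordinates $\xi$ centered at a point of $E\setminus D$, take $u=\Lambda|\xi|^2\omega(|\xi|/\e)$. At that point the left side of \eqref{eq:A2} grows like $\Lambda^2$. The right side stays bounded, because $\II(v_j,v_k)$ differs from a multiple of $\II(v_j,v_j)$ by a vector independent of $\Lambda$. Taking $\Lambda$ large and then $\e$ small, we obtain (A2) at all crossings and (A1) near $D\cup E$.

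Next take $u=\Lambda\sum_j\beta_j\rho_j^2\,\omega(\rho_j/\e)$. Here $\beta_j\ge0$ vanishes near $D\cup E$ and near the other circles, and equals $1$ at the points of $C_j$ where (A1) fails. This adds $2\Lambda\beta_j\,d\rho_j(v_j)^2$ to the left side of (A1), which therefore becomes positive for large $\Lambda$. We again take $\e$ small. A last $C^\infty$-small perturbation away from $D$ restores non-planarity.
\end{proof}

\section{Correction of an almost isometric map}

In this section we show that a sufficiently small error in the metric can be removed, even when the derivatives of the map are large.

\begin{proposition}\label{prop:correction}
Let $g_N$ $(N=1,2,\dots)$ be metrics converging in $C^\infty$ to a metric $g$. Let $f_N:M\to\R^4$ be immersions such that $|\II_{f_N}|$ has a positive lower bound independent of $N$, and such that for every $l$
$$\|f_N\|_l=O(N^l),\qquad \|g_{f_N}-g_N\|_0=O(N^{-l}).$$
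Then for large $N$ there is a $C^\infty$-map $f_N'$ with $g_{f'_N}=g_N$ and $\|f'_N-f_N\|_3\le N^{-3}$.
\end{proposition}

We use the standard smoothing operators $S_\lambda$ (see \cite{N2,H}), which satisfy
$$\|S_\lambda u\|_{l'}\le C\lambda^{l'-l}\|u\|_l,\qquad \|u-S_\lambda u\|_l\le C\lambda^{l-l'}\|u\|_{l'}\qquad(l\le l',\ \lambda\ge1),$$
and the product estimate $\|g_f\|_{l-1}\le C\|df\|_0\|f\|_l$.

\medskip\noindent
{\bf (The phases)} Cover $M$ by finitely many small discs, with a subordinate partition of unity. On each disc choose nine functions with pairwise independent differentials, divided into three triples. The squares of the differentials in a triple form a basis of the symmetric $2$-tensors, and we require $g$ to have positive coefficients in each of these bases. List all the functions as $\varphi_1,\dots,\varphi_I$. Let $L_j(h)$ be the coefficient of $d\varphi_j^2$ when a tensor $h$ is written in the basis of its triple, and let $\hat v_j$ be a $g$-unit vector in $\ker d\varphi_j$. We write $N^*$ for any power of $N$ whose exponent depends only on $I$.

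A quadratic form is determined by its values on three distinct lines. So there is $c>0$ such that, at each point of the support of a partition function $\beta$, one of its three triples satisfies $|\II_{f_N}(\hat v_j,\hat v_j)|\ge3c$ for all three members. Take a smooth function $\omega\ge0$ which is $0$ on $[0,4c^2]$ and $1$ on $[9c^2,\infty)$. For a triple $\tau$ belonging to $\beta$, set
$$\beta_\tau:=\beta\prod_{j\in\tau}\omega\bigl(|\II_{f_N}(\hat v_j,\hat v_j)|^2\bigr),\qquad
\chi_j:=\beta_\tau\Bigl(\sum_{\tau'}\beta_{\tau'}^2\Bigr)^{-1/2}\quad(j\in\tau).$$
Then $\|\chi_j\|_l\le C_l(N^*)^l$, and for every symmetric tensor $h$,
\begin{equation}\label{eq:decomp}
h=\sum_j\chi_j^2\,L_j(h)\,d\varphi_j^2 .
\end{equation}
For $h$ in a fixed $C^0$-neighborhood of $g$, the $L_j(h)$ have a positive lower bound on the supports of the partition functions.

Put $\psi_j:=N^{3j}\varphi_j$. By a {\it phase} we mean $\psi_j$ or $2\psi_j$ on $\operatorname{supp}\chi_j$, or $\psi_j\pm\psi_k$ $(k<j)$ on $\operatorname{supp}\chi_j\cap\operatorname{supp}\chi_k$. For such a phase $\psi$, the line $\ker d\psi$ makes an angle $O(N^{-3})$ with $\hat v_j$, while $\II_{f_N}=O(N^2)$. Hence, for large $N$ and a unit vector $v\in\ker d\psi$,
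\begin{equation}\label{eq:nonchar}
|\II_f(v,v)|\ge c\qquad\text{whenever }\|f-f_N\|_3\le2N^{-3}.
\end{equation}

\medskip\noindent
{\bf (One step of the iteration)} For an integer $R\ge40$, call $(f,\lambda,R)$ a {\it stage} if
$$\|f\|_{100R}\le\lambda^{97R},\qquad \|g_f-(1-\lambda^{-R})g_N\|_0\le\lambda^{-R-1}.$$

\begin{lemma}\label{lem:step}
There are numbers $p\ge4$, $N_0$ and $\Lambda_R$ $(R\ge40)$ with the following property. Let $(f,\lambda,R)$ be a stage with
$$N\ge N_0,\qquad\lambda\ge\max(N^p,\Lambda_R),\qquad\|f-f_N\|_3\le N^{-3},$$
and let $R'\in\{R,R+1\}$. Then there is a stage $(f',\lambda^{5/4},R')$ such that $\|f'-f\|_l\le1/\lambda$ for $l\le R/4$.
\end{lemma}

\begin{proof}
Constants may depend on $R$, but not on $N$, $\lambda$ or $f$. Only finitely many powers $N^*$ occur below, and we choose $p$ so that each is at most $\lambda^{1/100}$. We write $u=\OO(\lambda^s)$, and say that $u$ has order $s$, if $\|u\|_l\le C_l\lambda^{s+l}$ for all $l$. Set
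$$\delta:=\lambda^{-R},\quad\delta':=\lambda^{-5R'/4},\quad\mu:=\lambda^{6/5},\quad J:=30R,$$
$$\bar f:=S_\lambda f,\qquad h:=\delta^{-1}S_\lambda\bigl((1-\delta')g_N-g_f\bigr).$$
The definition of a stage gives $h=\OO(1)$, $\|h-g_N\|_0\le C/\lambda$, and
\begin{equation}\label{eq:smoothing}
\|\bar f-f\|_l\le C\lambda^{l-3R}\ \ (l\le100R),\qquad
\|g_{\bar f}+\delta h-(1-\delta')g_N\|_0\le C\lambda^{1-3R}.
\end{equation}
In particular \eqref{eq:nonchar} applies to $\bar f$. In the rest of the proof $\II$, $\nabla$, $\sharp$ and normal vectors refer to $\bar f$.

{\it The linearized equation.} Fix a phase $\psi$. Write a complex vector field along $\bar f$ as $Z=d\bar f(\alpha^\sharp)+\zeta$, where $\alpha$ is a $1$-form and $\zeta$ is normal. Then
$$2\,d\bar f\cdot d(e^{i\mu\psi}Z)=e^{i\mu\psi}\,\mathcal DZ,\qquad
\mathcal DZ:=2i\mu\,d\psi\,\alpha-2\,\II\cdot\zeta+2\nabla\alpha,$$
where $\nabla\alpha$ is symmetrized. For a symmetric tensor $H$, put
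$$\zeta_H:=-\frac{H(v,v)}{2|\II(v,v)|^2}\,\II(v,v)\qquad(0\ne v\in\ker d\psi).$$
The tensor $H+2\,\II\cdot\zeta_H$ vanishes on $(v,v)$, so it equals $2\,d\psi\,\alpha_H$ for a unique $1$-form $\alpha_H$. Define
$$G_0H:=\zeta_H+\frac{d\bar f(\alpha_H^\sharp)}{i\mu},\qquad TH:=\frac{2i}{\mu}\nabla\alpha_H,\qquad G:=G_0\sum_{n<J}T^n .$$
Then $\mathcal DG_0=1-T$, and hence $\mathcal DG=1-T^J$. These operators do not enlarge supports.

The coefficients of the linear maps $H\mapsto\zeta_H$ and $H\mapsto\alpha_H$, and the Christoffel symbols, are functions of the $2$-jet of $\bar f$. By \eqref{eq:nonchar} their denominators are bounded below, so their $l$-th derivatives with respect to the jet variables are at most $C_l(N^*)^{l+1}$. Also $\|\bar f\|_{l+2}\le C_lN^3\lambda^{l-1}$ for $l\ge1$. By the chain rule all these coefficients are $\OO(\lambda^{1/100})$. Since $\lambda/\mu=\lambda^{-1/5}$, the operator $T$ lowers the order by at least $1/6$.

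{\it The amplitudes.} For $\psi=\psi_j$, let $\n_j$ be a unit normal field perpendicular to $\II(v,v)$. It exists because the normal bundle is orientable over a disc, and it obeys the same bounds as the coefficients above. For real functions $u=(u_j)$ set
$$Z_j:=(1-G\mathcal D)(N^{-3j}\chi_ju_j\n_j),\qquad
X:=\frac{\sqrt2}{\mu}\sum_j\operatorname{Re}(e^{i\mu\psi_j}Z_j).$$
The tensor $H=\mathcal D(N^{-3j}\chi_ju_j\n_j)$ is a multiple of $\II\cdot\n_j$, so $\zeta_H=0$. Thus every term of $GH$ contains a factor $1/\mu$. It follows that
$$dX=\sqrt2\sum_j\operatorname{Re}(e^{i\mu\psi_j}B_j),\qquad B_j=i\chi_ju_j\n_j\,d\varphi_j+E_ju_j,$$
where the linear operator $E_j$ lowers the order by at least $1/8$. Therefore
\begin{equation}\label{eq:square}
dX\cdot dX=\sum_j\chi_j^2u_j^2\,d\varphi_j^2+Q(u,u)+\sum_\psi\operatorname{Re}(e^{i\mu\psi}H_\psi).
\end{equation}
Here $\psi$ runs over the phases $2\psi_j$ and $\psi_j\pm\psi_k$, and the $H_\psi$ are products of the $B_j$ and their conjugates. The real bilinear operator $Q$ sends arguments of orders $s,s'$ to a tensor of order $s+s'-1/10$.

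Define
$$u^{0}:=0,\qquad u_j^{n+1}:=\sqrt{L_j\bigl(h-Q(u^n,u^n)\bigr)}\qquad(0\le n<J).$$
If $N_0$ and $\Lambda_R$ are large, induction shows that the radicands have a fixed positive lower bound and that $u^n=\OO(1)$. For $n\ge1$ we have
$$u_j^{n+1}-u_j^n=\frac{L_j\bigl(Q(u^{n-1},u^{n-1})-Q(u^n,u^n)\bigr)}{u_j^{n+1}+u_j^n},$$
so $u^{n+1}-u^n=\OO(\lambda^{-n/10})$. We take $u:=u^J$. By \eqref{eq:decomp}, the first two terms on the right of \eqref{eq:square} add up to $h+\OO(\lambda^{-3R})$.

{\it The new map.} Using for each phase its own operator $G$, set
$$Y:=-\sum_\psi\operatorname{Re}(e^{i\mu\psi}GH_\psi),\qquad f':=\bar f+\delta^{1/2}X+\delta Y .$$
From $\mathcal DG=1-T^J$ we get
$$\|d\bar f\cdot dX\|_0+\|dX\cdot dX+2\,d\bar f\cdot dY-h\|_0\le C\lambda^{1-3R}.$$
Since $\mu N^*\le\lambda^{1.21}$, we also have $\|X\|_l+\|Y\|_l\le C_l\lambda^{1+1.21\,l}$ for all $l$. Expanding $g_{f'}$ and using \eqref{eq:smoothing}, we obtain
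\begin{align*}
\|g_{f'}-(1-\delta')g_N\|_0&\le C\lambda^{5-3R/2},\\
\|f'\|_{100R'}&\le C\lambda^{121R'},\\
\|f'-f\|_l&\le C\lambda^{1+1.21\,l-R/2}\le C\lambda^{-2}\qquad(l\le R/4).
\end{align*}
For $R\ge40$ we have $5-\frac32R<-\frac54(R'+1)$ and $121R'<\frac54\cdot97R'$. So the constants are absorbed when $\Lambda_R$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correction}]
Put $\lambda_0:=N^p$, $\lambda_{n+1}:=\lambda_n^{5/4}$, $R_0:=40$ and $f^0:=(1-\lambda_0^{-40})^{1/2}f_N$. For large $N$, the triple $(f^0,\lambda_0,R_0)$ is a stage and $\lambda_0\ge\Lambda_{40}$. Apply Lemma \ref{lem:step} repeatedly, with $R_{n+1}=R_n+1$ if $\lambda_{n+1}\ge\Lambda_{R_n+1}$, and $R_{n+1}=R_n$ otherwise. Its hypotheses persist, since
$$\|f^0-f_N\|_3+\sum_n\lambda_n^{-1}\le3N^{-p}\le N^{-3}.$$
As $R_n\to\infty$, the maps $f^n$ converge in every $C^l$. The limit induces $g_N$.
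\end{proof}

\section{A corrugation which preserves the isotopy type}

Fix a disc system and one of its charts, which we write as $(x,y)$, with $\rho$, $U$ and $C$ as before. An {\it amplitude} is a smooth function $a$ on $M$ which is positive on $U$, zero outside $U$, and a constant multiple of $e^{-1/\rho}$ at the points of $U$ near $C$.

\begin{proposition}\label{prop:corrugation}
Let $f$ be an adapted embedding with $g_f$ admissible, and let $a$ be an amplitude. Then $f$ is a uniform limit of adapted embeddings $f'$, isotopic to $f$, which induce the metric $g':=g_f+a^2dx^2$.

Moreover, suppose that $o\in U$ lies on none of the circles and that $g'$ has negative curvature at $o$. Then $f'$ can be chosen with an elliptic point arbitrarily near $o$.
\end{proposition}

We write $\av{\cdot}$ for the mean with respect to an extra variable $t\in S^1=\R/2\pi\boldsymbol Z$. Let $\T$ be the algebra of smooth functions on $U\times S^1$ each of whose derivatives is bounded by a constant times some power of $1/\rho$. It is closed under $u\mapsto\int_0^yu\,dy$, and under substitutions $t\mapsto t+\psi(x,y)$ with $\psi\in\T$. The spaces $a\T$, $a^2\T$ and
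$$\A:=\{u\in a\T\,;\ \av u\in a^2\T\}$$
are closed under differentiation, and their elements extend smoothly by zero to $M\times S^1$. We use the same notation for vector-valued functions.

\medskip\noindent
{\bf (The circle of velocities)} By admissibility, $f_y$ and $f_{yy}$ are independent on $\bar U$, and the plane
$$P:=\{f_y,f_{yy}\}^\perp$$
contains no non-zero tangent vector. Write $f_x=c\,f_{yy}+c'f_y+z$ with $z\in P$. Then $c$ never vanishes, since otherwise $f_x-c'f_y\in P$. Projection to the normal plane is an isomorphism on $P$, and it sends $z$ to $-c\,\II(\partial_y,\partial_y)$. By (A1), $z\ne0$ near $C$, and $z/|z|$ extends from there to a unit section of $P$ over $\bar U$. So we can identify the planes $P$ isometrically with the complex plane, in such a way that $z$ is real and positive near $C$. Set
$$r:=\sqrt{|z|^2+a^2}>0,\qquad\Gamma(x,y,\vartheta):=f_x-z+re^{i\vartheta}.$$
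Then $\Gamma-f_x\in P$ and $|\Gamma|^2=|f_x|^2+a^2$.

The vectors $\Gamma,f_y,f_{yy}$ are independent. Let $b\,\m$, with $b>0$ and $|\m|=1$, be the component of $f_{yy}$ perpendicular to $\Gamma$ and $f_y$. Then $\m$ and $\n:=ie^{i\vartheta}$ form an orthonormal basis of $\{\Gamma,f_y\}^\perp$. Put
$$\ell:=(\Gamma_y\cdot\m)\,dx+b\,dy,\qquad q_0:=\Gamma_y\cdot\n .$$
All these quantities are smooth in $(x,y,\vartheta)\in\bar U\times S^1$. Let $\kappa$ be the curvature of $g'$ multiplied by the determinant of $g'$ in the chart.

On $C$, the metrics $g'$ and $g_f$ agree to infinite order. For $\vartheta=0$ we have there $b\,\m=\II(\partial_y,\partial_y)$ and $\ell=\II(\partial_y,\cdot)\cdot\m$. So by (A2) there is $\eta\in(0,1)$ such that, for all $k$,
\begin{equation}\label{eq:collar}
\ell(v_k)^2+\kappa\,dx(v_k)^2>0\qquad\text{on }C_k\cap\{0\le\rho\le\eta\}\text{ when }|\vartheta|\le\eta .
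\end{equation}
(For $C_k=C$ the left side is $b^2$.)

\medskip\noindent
{\bf (The loops)} We now substitute a function $\theta(x,y,t)$ for $\vartheta$, and write
$$w:=\Gamma(x,y,\theta),\qquad q:=w_y\cdot\n=q_0+r\theta_y .$$
Note that $w_t=r\theta_t\n$ and $w_y\cdot\m=\Gamma_y\cdot\m$.

\begin{lemma}\label{lem:loops}
There is $\theta\in a\T$ with the following properties.
\begin{enumerate}
\item $\theta=A(x,y)\cos s$, where $A>0$ on $U$ and $t\mapsto s(x,y,t)$ is a diffeomorphism of $S^1$. Near $C$, the function $A/a$ is smooth and positive up to $C$, and $s-t$ is independent of $t$.
\item $\av w=f_x$. The $t$-primitive $V_0$ of $w-f_x$ with mean zero lies in $\A$, and satisfies $\av{V_{0,t}\cdot V_{0,y}}=0$.
\item The function $B_k:=\ell(v_k)^2+(\kappa+q^2)\,dx(v_k)^2$ is positive at each point of $(C_k\cap\bar U)\times S^1$ where $\theta_t\,dx(v_k)=0$.
\item If a point $o$ is given as in Proposition \ref{prop:corrugation}, then $0<q^2<-\kappa$ at $o$ when $s=0$.
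\end{enumerate}
\end{lemma}

\begin{proof}
We first choose $A$. The function $\av{e^{iA\cos t}}=1-A^2/4+\cdots$ is real and even in $A$, and $1-|z|^2/r^2=a^2/r^2$. So near $C$ the equation $\av{e^{iA_0\cos t}}=z/r$ has a solution $A_0$ with $A_0/a$ smooth and positive. Take $\eta_1<\eta$ so small that $z>0$ and $A_0\le\eta/2$ for $\rho\le3\eta_1$. Choose a smooth function $A_1$ on $U$ with
$$A_1=A_0\ \ (\rho\le\eta_1),\qquad A_1\ge A_0\ \ (\rho\le3\eta_1),\qquad A_1=\pi\ \ (\rho\ge2\eta_1).$$

The compact set $\Sigma:=\bigcup_kC_k\cap\{\rho\ge\eta_1\}$ meets each line $x=\mathrm{const}$ in a finite set, by (D2). The length cut from this line by the closed $\e$-neighborhood of $\Sigma$ is upper semicontinuous in $x$ and decreases to $0$ with $\e$. Hence it tends to $0$ uniformly. Given $\Lambda$, we integrate with respect to $y$ a bump function of height $\Lambda$ concentrated near $\Sigma$, and cut off the result near $C$. This gives a function $\sigma$, compactly supported in $U$, with $0\le\sigma\le\eta/2$ and $\sigma_y=\Lambda$ on $\Sigma$. Put $A:=A_1+\sigma$, with $\Lambda$ so large that
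\begin{equation}\label{eq:steep}
\kappa+(q_0\pm rA_y)^2>0\qquad\text{on }\Sigma,\text{ for all }\vartheta .
\end{equation}

At every point of $U$, the number $z/r$ lies in the interior of the convex hull of the arc $\{e^{i\vartheta}\,;\,|\vartheta|\le A\}$. This persists under $C^0$-small compactly supported changes of $A$. If $o$ is given, we make such a change near $o$, keeping $A(o)$ and adjusting $A_y(o)$ so that
$$0<\bigl(q_0(o,A(o))+rA_y(o)\bigr)^2<-\kappa(o).$$

Next we seek a positive smooth density $\varpi(x,y,s)$, of mean $1$ in $s\in S^1$, for which $\varpi\,e^{iA\cos s}$ has mean $z/r$. At a fixed point, the means obtained from positive smooth densities form a convex dense subset of the hull, so they include its interior. A solution extends smoothly to nearby points, because the functions $1$, $\cos(A\cos s)$ and $\sin(A\cos s)$ of $s$ are linearly independent. Near $C$ we can take $\varpi=1$. A partition of unity gives $\varpi$ on $U$.

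Define $s(x,y,t)$ by $t=\int_0^s\varpi$, and put $\theta:=A\cos s$. Then $\av w=f_x$, $V_0\in\A$, and
\begin{equation}\label{eq:variance}
\av{|V_{0,t}|^2}=r^2-|z|^2=a^2 .
\end{equation}
Replacing $t$ by $t+\psi(x,y)$ adds $a^2\psi_y$ to $\av{V_{0,t}\cdot V_{0,y}}\in a^2\T$. A suitable $\psi\in\T$ therefore gives (2), and it preserves (1).

At a point of $U$ where $\theta_t=0$ we have $\sin s=0$, so $\theta_y=A_y\cos s=\pm A_y$. This proves (4), and with \eqref{eq:steep} it gives $B_k>0$ at such points of $\Sigma$. Where $\rho\le\eta_1$ we have $|\theta|\le\eta$, and \eqref{eq:collar} applies. Where $dx(v_k)=0$ we have $B_k=b^2dy(v_k)^2>0$. This proves (3).
\end{proof}

\medskip\noindent
{\bf (The formal solution)} We look for a map of the form $f+\e V(\e,x,y,x/\e)$. The components of its metric error are the values at $t=x/\e$ of
\begin{align*}
E_{11}&:=|f_x+V_t+\e V_x|^2-|f_x|^2-a^2,\\
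E_{12}&:=(f_x+V_t+\e V_x)\cdot(f_y+\e V_y)-f_x\cdot f_y,\\
E_{22}&:=|f_y+\e V_y|^2-|f_y|^2 .
\end{align*}

\begin{lemma}\label{lem:formal}
There is a smooth map $V:[0,1]\times M\times S^1\to\R^4$, vanishing outside $U$ and equal to $V_0$ at $\e=0$, for which $E_{11}$, $E_{12}$ and $E_{22}$ vanish to infinite order at $\e=0$.
\end{lemma}

\begin{proof}
By Borel's lemma it suffices to find $V_1,V_2,\ldots\in\A$ such that $V=\sum_{j<n}\e^jV_j$ satisfies
\begin{equation}\label{eq:order}
E_{11},\ E_{12}=O(\e^n),\qquad\av{E_{12}},\ E_{22}=O(\e^{n+1}).
\end{equation}
A $P$-valued function $Z$ satisfies $f_y\cdot Z_t=0$ and $f_y\cdot Z_y=-f_{yy}\cdot Z=0$. Since $V_0$ is $P$-valued, Lemma \ref{lem:loops} (2) gives \eqref{eq:order} for $n=1$.

Assume \eqref{eq:order} for some $n\ge1$. Apart from $a^2$, the errors consist of terms quadratic in $V$, and of terms linear in $V$ with coefficients independent of $t$. So all their coefficients as polynomials in $\e$ lie in $\A$. Adding $\e^nW$ to $V$ gives \eqref{eq:order} for $n+1$, provided that
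\begin{gather}
f_y\cdot W_t=F_1,\qquad f_y\cdot W_y=F_2,\label{eq:one}\\
w\cdot W_t=F_3,\label{eq:two}\\
\av{W_t\cdot V_{0,y}+f_y\cdot W_x+w\cdot W_y}=F_4 .\label{eq:three}
\end{gather}
Here $F_1,F_2,F_3\in\A$ and $F_4\in a^2\T$ come from the leading coefficients of $E_{12}$, $E_{22}$, $E_{11}$ and $\av{E_{12}}$, respectively, and $\av{F_1}=0$. We solve these equations in turn.

Let $u$ be the $t$-primitive of $F_1$ with mean zero. Define $W'$, with values in $P^\perp$, by $W'\cdot f_y=u$ and $W'\cdot f_{yy}=u_y-F_2$. Then $W'\in\A$ solves \eqref{eq:one}, and so does $W'+Z$ for any $P$-valued $Z$.

Equation \eqref{eq:two} becomes $w\cdot Z_t=rF$, where $F:=(F_3-w\cdot W'_t)/r\in\A$. We take
$$Z_t=(F+iS)e^{i\theta},\qquad S=s_1(x,y)\cos\theta+s_2(x,y)\sin\theta .$$
This has mean zero exactly when
$$\av{S\cos\theta}=-\av{F\sin\theta},\qquad\av{S\sin\theta}=\av{F\cos\theta}.$$
Both right sides lie in $a^2\T$. The matrix of this system for $(s_1,s_2)$ is the Gram matrix of $\cos\theta$ and $\sin\theta$, which is invertible on $U$ because $\theta$ is not constant in $t$. Near $C$, by Lemma \ref{lem:loops} (1), it is diagonal, and its entries are $1$ and $a^2$ up to smooth positive factors. Hence $s_1\in a^2\T$, $s_2\in\T$ and $S\in a\T$. The primitive $Z$ with mean zero thus lies in $\A$.

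Finally, add $\psi(x,y)V_{0,t}$ to $W'+Z$. This preserves \eqref{eq:one}, and also \eqref{eq:two}, because $w\cdot w_t=0$. By \eqref{eq:variance}, the left side of \eqref{eq:three} changes by
$$\psi_y\av{|V_{0,t}|^2}+\psi\av{(V_{0,t}\cdot V_{0,y})_t}=a^2\psi_y .$$
That left side lies in $a^2\T$ for every $W\in\A$. So integration in $y$ gives $\psi\in\T$ solving \eqref{eq:three}, and we set $V_n:=W'+Z+\psi V_{0,t}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corrugation}]
There are finitely many crossings in $U$, and at each of them $\theta_t$ has two zeros on $S^1$. So we can choose constants $t_N$ such that, with $t=Nx+t_N$, the values of $|\theta_t|$ at these crossings have a positive lower bound independent of $N$. From now on $t$ has this value. Set
$$f_N:=f+N^{-1}V(N^{-1},x,y,t).$$
On $\bar U$, the map $F=f_N$ satisfies
\begin{equation}\label{eq:jets}
\begin{gathered}
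F_x=w+O(1/N),\qquad F_y=f_y+O(1/N),\\
F_{xx}=Nr\theta_t\n+O(1),\quad F_{xy}=w_y+O(1/N),\quad F_{yy}=f_{yy}+O(1/N).
\end{gathered}
\end{equation}
Thus $\II_F(\partial_y,\partial_y)=b\,\m+O(1/N)$ on $\bar U$, while $f_N=f$ elsewhere. By Lemma \ref{lem:formal}, Proposition \ref{prop:correction} applies with $g_N=g'$. For large $N$ it gives a non-planar immersion $f'=f'_N$ inducing $g'$. This map also satisfies \eqref{eq:jets}. It converges to $f$ uniformly on $M$, and in $C^2$ on $M\setminus U$.

{\it The isotopy.} Put $f^\tau:=f+\tau(f'-f)$ for $0\le\tau\le1$. For $p\in\bar U$ let $\pi_p$ be the orthogonal projection to $P_p^\perp$, and for $p\notin\bar U$ the projection to the tangent plane. In both cases $\pi_p\circ df_p$ is invertible. Up to $O(1/N)$, the form $df^\tau-df$ is bounded and $P$-valued on $\bar U$, and zero elsewhere. Hence $p$ has a convex coordinate neighborhood, independent of $\tau$ and of large $N$, on which $\pi_p\circ df^\tau$ is so close to $\pi_p\circ df_p$ that $\pi_p\circ f^\tau$ is an injective immersion. Finitely many such neighborhoods cover $M$. Since $f$ is injective and $f^\tau\to f$ uniformly, all the $f^\tau$ are embeddings for large $N$.

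{\it The second fundamental form.} Write $\II':=\II_{f'}$ and $\II'(\partial_y,\partial_y)=b'\m'$, with $b'>0$ and $|\m'|=1$. On $\bar U$ let $\n'$ be the unit normal perpendicular to $\m'$ and close to $\n$. Set $\ell':=\II'(\partial_y,\cdot)\cdot\m'$ and $q':=\II'(\partial_x,\partial_y)\cdot\n'$. By \eqref{eq:jets}, the quantities $b',\m',\n',\ell',q'$ differ from $b,\m,\n,\ell,q$ by $O(1/N)$. The Gauss equation determines $\II'(\partial_x,\partial_x)\cdot\m'$, and we obtain
\begin{equation}\label{eq:newII}
\II'=\frac{\ell'^2+(\kappa+q'^2)\,dx^2}{b'}\,\m'+(2q'\,dx\,dy+\varsigma\,dx^2)\,\n',\qquad\varsigma=Nr\theta_t+O(1).
\end{equation}

{\it Condition {\rm(A1)}.} On $\bar U$ put $\nu':=\m'+\theta_t\n'$. With $\xi:=\theta_t\,dx(v_k)$, formula \eqref{eq:newII} gives
$$\II'(v_k,v_k)\cdot\nu'=\frac{B_k}{b}+Nr\xi^2+O(|\xi|)+O(1/N)\qquad\text{on }C_k\cap\bar U .$$
By Lemma \ref{lem:loops} (3) and compactness, this is positive for large $N$ when $|\xi|$ is below a fixed threshold. Above that threshold the term $Nr\xi^2$ dominates.

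On $C$ we have $\nu'=\m'$. Near $C$, the vector $\II_f(\partial_y,\partial_y)$ has positive inner product with $\nu$ by (A1), and with $\II_f(v_k,v_k)$ along $C_k$ by \eqref{eq:A2}. So, in a fixed thin collar outside $U$, we may interpolate linearly between $\m'$ and the normal part of $\nu$. This extends $\nu'$ to $M$, without zeros on the closed discs, and (A1) holds.

{\it Condition {\rm(A2)}.} At crossings outside $U$ this follows from the $C^2$-convergence. At a crossing of $C_j$ and $C_k$ in $U$ we have $\II'=Nr\theta_t\,dx^2\,\n+O(1)$, and $dx(v_j)\,dx(v_k)\ne0$ by (D3). By the choice of $t_N$, the square in (A2) tends to infinity. The other term depends only on $g'$. Thus $f'$ is adapted.

{\it The elliptic point.} By Lemma \ref{lem:loops} (4), there is a short closed interval of $t$ on which $0<q^2<-\kappa$ near $o$, and at whose ends $\theta_t$ has opposite signs. The variable $t=Nx+t_N$ runs through this interval on a segment within distance $O(1/N)$ of $o$. At the ends of the segment, $\varsigma$ is of size $N$ with opposite signs. So at some point of it $2q'dx\,dy+\varsigma\,dx^2=2q'\ell'dx/b'$. There
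$$b'\,\II'=\bigl(\ell'^2-|\kappa+q'^2|\,dx^2\bigr)\m'+2q'\,\ell'dx\,\n',$$
and this point is elliptic.
\end{proof}

\section{Proofs of Theorems A and B}

We first combine the corrugations.

\begin{proposition}\label{prop:global}
Let $f$ be a non-planar embedding, and let $g=g_f+\gamma h$, where $h$ is a metric and $\gamma\ge0$ is a smooth function. Suppose that
\begin{enumerate}
\item[(a)] $f$ has a nowhere vanishing normal field, or
\item[(b)] $f$ has an elliptic point $p\notin\operatorname{supp}\gamma$.
\end{enumerate}
Then $f$ is a uniform limit of non-planar embeddings which are isotopic to $f$ and induce $g$. If $\gamma(o)>0$ and $g$ has negative curvature at $o$, they can be chosen with an elliptic point arbitrarily near $o$.
\end{proposition}

\begin{proof}
In case (a), let $\nu$ be the given field and $D:=\emptyset$. In case (b), take a normal field $\nu$ without zeros on $M\setminus\{p\}$. It exists because $M\setminus\{p\}$ is homotopy equivalent to a graph. Let $D$ be a small closed disc around $p$ which consists of elliptic points and misses $\operatorname{supp}\gamma$. Near $\partial D$ there is a continuous line field $\mathcal L$ such that $\II(v,v)$ is a positive multiple of $\nu$ for $0\ne v\in\mathcal L$. The inequalities in (A1) and (A2) hold when $v_j$ and $v_k$ span $\mathcal L$. So near $\partial D$ they hold whenever $v_j$ and $v_k$ lie within some fixed angle of $\mathcal L$.

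{\it The discs.} At each point of $M\setminus\operatorname{int}D$ choose three pairwise independent covectors. Outside $D$ we require their squares to add up to $h$. On $\partial D$ we require their kernels to lie within half the above angle of $\mathcal L$. For each covector take coordinates $(x,y)$ centered at the point, with $dx$ equal to that covector there. Replace $x$ by $x+\Lambda y^2$ with $\Lambda$ large. Then near the point the level curves of $x$ have non-zero geodesic curvature for all the metrics
\begin{equation}\label{eq:path}
g_f+\tau\gamma h\qquad(0\le\tau\le1).
\end{equation}
We take a small coordinate disc and rescale it to the unit disc. Closed discs centered outside $D$ are to miss $D$. Those centered on $\partial D$ are to miss $p$ and $\operatorname{supp}\gamma$, and on them $\partial_y$ is to stay within the above angle of $\mathcal L$.

By compactness and general position, finitely many of these triples give a disc system for which the metrics \eqref{eq:path} are admissible, and (A1) and (A2) hold on $D$. Let $L_j$ be the coefficient of $dx_j^2$ in the basis given by its triple. Using a partition of unity on $M\setminus\operatorname{int}D$ supported near the centers, we get functions $\chi_j\ge0$, compactly supported in $U_j$, such that $\chi_jL_j(\gamma h)\ge0$ and
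$$k=\sum_j\chi_jL_j(k)\,dx_j^2$$
for every symmetric tensor $k$ vanishing on $D$.

{\it The amplitudes.} Put $h_*:=\sum_je^{-2/\rho_j}dx_j^2$, each term being extended by zero outside $U_j$. Apply Proposition \ref{prop:correction} with $f_N=f$ and $g_N=g_f-e^{-N}h_*$. This gives an arbitrarily small $\eta>0$ and an embedding $f_1$, arbitrarily $C^3$-close to $f$, with $g_{f_1}=g_f-\eta h_*$. With $\nu$ replaced by its normal part, $f_1$ satisfies the hypotheses of Lemma \ref{lem:start}. So there is an adapted embedding $f_2$, $C^1$-close to $f_1$, such that $k:=g_{f_2}-g_{f_1}$ vanishes on $D$ and is arbitrarily $C^1$-small. Then
$$g-g_{f_2}=\sum_ja_j^2\,dx_j^2,\qquad a_j^2:=\chi_jL_j(\gamma h-k)+\eta\,e^{-2/\rho_j}.$$
If $k$ is small enough compared with $\eta$, each $a_j$ is an amplitude. If $\eta$ and $k$ are small, the segment from $g_{f_2}$ to $g$ is $C^1$-close to \eqref{eq:path}, and so it consists of admissible metrics.

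{\it The corrugations.} Add the tensors $a_j^2dx_j^2/n$ to $g_{f_2}$ one at a time, running $n$ times through the list of charts. The metrics so obtained are within $O(1/n)$ of the segment in $C^1$, so they are all admissible for large $n$. Proposition \ref{prop:corrugation} realizes them successively by adapted embeddings, each isotopic to the preceding one and arbitrarily $C^0$-close to it. The last one induces $g$.

If $o$ is given, we move it slightly so that it lies on no circle. We put a disc containing $o$ at the end of the list, and use the second assertion of Proposition \ref{prop:corrugation} in the last step.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose first that $M$ is closed. A $C^1$-small change of $f$ affects neither the hypotheses nor the isotopy type. In case (i), we make $f$ non-planar and apply Proposition \ref{prop:global} (a) with $\gamma=1$ and $h=g-g_f$.

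In case (ii), let $o$ be a point of negative curvature, and take $p\ne o$. By adding a cut-off quadratic normal field, as in the proof of Lemma \ref{lem:start}, we make $p$ an elliptic point. We then make $f$ non-planar and set $h:=g-g_f$. Choose $\gamma:M\to[0,1]$ equal to $0$ near $p$ and to $1$ near $o$. The metric $g_f+\gamma h$ agrees with $g$ near $o$. By Proposition \ref{prop:global} (b), it is induced by a non-planar embedding $\hat f$, close and isotopic to $f$, which has an elliptic point outside $\operatorname{supp}(1-\gamma)$. Since $g=g_{\hat f}+(1-\gamma)h$, a second application of Proposition \ref{prop:global} (b) finishes the closed case.

If $M$ has boundary, it is homotopy equivalent to a graph, so $f$ has a unit normal field $\nu$. Extend $f$ and $\nu$ to a slightly larger compact surface $M'$. For small $\e$, the map $(p,u)\mapsto f(p)+u\nu(p)$ embeds $M'\times[0,\e]$. After rounding the corners, the boundary of this $3$-manifold is a closed connected surface containing $f(M)$. Its outward normal within the $3$-manifold vanishes nowhere. We extend $g-g_f$ to a positive definite tensor on this closed surface, apply case (i), and restrict the result to $M$.
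\end{proof}

\begin{proof}[Proofs of Theorem A and Corollary C]
Every closed surface embeds smoothly into $\R^4$, and a homothety makes the embedding strictly short without changing its isotopy type. If the surface is orientable, (i) holds. If $\chi<0$, (ii) holds by the Gauss--Bonnet theorem. The last construction in the proof of Theorem B, applied to a M\"obius strip, gives a Klein bottle satisfying (i). This covers every closed surface except the projective plane, and proves Theorem A. Corollary C follows in the same way, starting from the given embedding and a metric of the required constant curvature.
\end{proof}

\begin{thebibliography}{CHI}
\bibitem[CHI]{CHI} W. Cao, J. Hirsch and D. Inauen, {\it A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent}, preprint (2025).
\bibitem[G1]{G1} M. Gromov, {\it Partial Differential Relations}, Springer, 1986.
\bibitem[G2]{G2} M. Gromov, {\it Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. {\bf 54} (2017), 173--245.
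\bibitem[GR]{GR} M. Gromov and V. A. Rokhlin, {\it Embeddings and immersions in Riemannian geometry}, Russian Math. Surveys {\bf 25}:5 (1970), 1--57.
\bibitem[HW]{HW} B. Halpern and C. Weaver, {\it Inverting a cylinder through isometric immersions and isometric embeddings}, Trans. Amer. Math. Soc. {\bf 230} (1977), 41--70.
\bibitem[H]{H} R. S. Hamilton, {\it The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. {\bf 7} (1982), 65--222.
\bibitem[Ka]{Ka} A. K\"all\'en, {\it Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. {\bf 16} (1978), 29--50.
\bibitem[K]{K} N. H. Kuiper, {\it On $C^1$-isometric imbeddings I, II}, Indag. Math. {\bf 17} (1955), 545--556, 683--689.
\bibitem[KU]{KU} Y. Kurono and M. Umehara, {\it Flat M\"obius strips of given isotopy type in $\R^3$ whose centerlines are geodesics or lines of curvature}, Geom. Dedicata {\bf 134} (2008), 109--130.
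\bibitem[M]{M} W. S. Massey, {\it Proof of a conjecture of Whitney}, Pacific J. Math. {\bf 31} (1969), 143--156.
\bibitem[N1]{N1} J. Nash, {\it $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60} (1954), 383--396.
\bibitem[N2]{N2} J. Nash, {\it The imbedding problem for Riemannian manifolds}, Ann. of Math. {\bf 63} (1956), 20--63.
\bibitem[O]{O} OpenAI, {\it Smooth isometric immersions of closed surfaces into Euclidean four-space}, preprint (September 2026), github.com/openai/math.
\bibitem[P]{P} \`E. G. Poznyak, {\it Isometric immersions of two-dimensional Riemannian metrics in Euclidean space}, Russian Math. Surveys {\bf 28}:4 (1973), 47--77.
\bibitem[R]{R} P. R\o gen, {\it Embedding and knotting of flat compact surfaces in 3-space}, Comment. Math. Helv. {\bf 76} (2001), 589--606.
\bibitem[S]{S} R. E. Schwartz, {\it The optimal paper Moebius band}, Ann. of Math. {\bf 201} (2025), 291--305.
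\end{thebibliography}

\end{document}
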